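# The random-coding exponent is exact beyond the critical rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a general memoryless channel, the optimal error exponent has been known at positive rates only down to the critical rate, where the random-coding and sphere-packing bounds separate. We prove that the random-coding exponent remains exact on an interval of rates below the critical rate. This holds for every finite-input channel of positive capacity whose output laws have a common part, with no symmetry assumption. For very noisy channels we determine the exponent exactly at all but a vanishing fraction of rates. We also prove the corresponding theorem for Slepian–Wolf coding with a relative delay. It shows that Merhav's universal scheme is optimal among all codes on a new range of rates.

## 1. Introduction

Merhav [1] constructed a Slepian–Wolf decoder that knows neither the source nor the relative delay, yet attains the same random-binning exponent as the MAP decoder. This leaves open whether some other code does better. That question is the source-coding form of the reliability-function problem, and we treat the source and channel problems together.

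Logarithms are natural. A channel $W$ has a finite input alphabet $\mathcal X$ of size $q$, a standard Borel output space, and output densities $w_a$, $a\in\mathcal X$, with respect to a measure $\mu$. Its capacity is $C$. Its reliability function is
$$E(R)=\limsup_{n\to\infty}-\tfrac1n\log P_e(n,R),$$
where $P_e(n,R)$ is the least average error probability of a length-$n$ code with $\lceil e^{nR}\rceil$ words. Put
$$E_0(\rho)=\max_P\Big[-\log\int\Big(\sum_aP(a)w_a^{1/(1+\rho)}\Big)^{1+\rho}d\mu\Big],$$
$$E_r(R)=\max_{0\le\rho\le1}[E_0(\rho)-\rho R],\qquad E_{sp}(R)=\sup_{\rho\ge0}[E_0(\rho)-\rho R].$$
The critical rate is $R_{cr}=\inf\{R>0:E_r(R)=E_{sp}(R)\}$.

### Previous results

The classical bounds $E_r\le E\le E_{sp}$ determine $E(R)$ for $R\ge R_{cr}$ [2, 3, 4, 6]. Shannon, Gallager and Berlekamp [3] also determined the limit at rate zero for discrete channels.

Between zero and $R_{cr}$, exact results have been confined to special channels:

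- Building on Litsyn [7], Barg and McGregor [8] proved $E=E_r$ on an interval below $R_{cr}$ for the binary symmetric channel with crossover probability $0.046\le p<1/2$. Burnashev [9] extended this to all $0<p<1/2$.
- Analogous results hold for the power-constrained Gaussian channel [8, 10, 11].
- The reliability function is known at all rates for certain continuous-time channels, such as the Poisson channel [12].

The first two groups of results use linear-programming bounds specific to the Hamming cube and the sphere. Somekh-Baruch [13] improved the low-rate converse for general discrete channels, and Dalai and Polyanskiy [14] did so for typewriter channels. I know of no earlier exact result in this range for a general class of channels, nor for the binary erasure, Z, or binary-input Gaussian channel.

For source coding with side information, the random-binning and sphere-packing exponents likewise agree only up to a critical rate [15, 16].

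### New results

Define the Doeblin coefficient
$$\beta(W)=\int\min_a w_a\,d\mu .$$
For a discrete channel, $\beta(W)>0$ means that some output is reachable from every input. The condition holds for all channels with positive transition probabilities, all binary-input channels that are not noiseless, erasure channels, and every finite constellation in Gaussian noise.

**Theorem 1.** *Let $C>0$ and $\beta(W)>0$. There is $R_*\in(0,R_{cr})$ such that*
$$E(R)=E_r(R)\qquad\text{for all }R\ge R_*.$$
*Moreover, $E(R)<E_{sp}(R)$ for every $0<R<R_{cr}$.*

Some hypothesis is necessary, since a noiseless channel has $E=\infty$ below $R_{cr}=C$. Nor can $R_*$ be zero, because expurgation beats random coding at low rates [2]. The interval given by our proof is short in general, and for the binary symmetric channel we do not claim to improve on [9]. For very noisy channels, however, it covers almost all rates.

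**Theorem 2.** *For every $\gamma>0$ there is $\zeta_0>0$ with the following property. If $0<\zeta\le\zeta_0$ and $w_a\le(1+\zeta)w_{a'}$ for all $a,a'$, then $E(R)=E_r(R)$ for all $R\ge\gamma\zeta^2$.*

In the usual very noisy families, $C$ is of order $\zeta^2$. Theorem 2 therefore turns the classical first-order approximation of their reliability function [2, 3] into an identity on $[o(C),C]$.

Now take the source model of [1]. The pairs $(X_i,Y_{i+d})$ are i.i.d. with law $P_{XY}$ on finite alphabets, both marginals are positive, and $d/n\to\delta\in[0,1)$. Define the convex function
$$\Gamma(\rho)=(1-\delta)\log\sum_y\Big(\sum_xP_{XY}(x,y)^{\frac1{1+\rho}}\Big)^{1+\rho}+\delta\log\Big(\sum_xP_X(x)^{\frac1{1+\rho}}\Big)^{1+\rho}.$$
Random binning with Merhav's decoder attains the exponent $\min\{E_{x|y},E_{y|x},E_{xy}\}$. The three terms correspond to errors in $X^n$ alone, in $Y^n$ alone, and in both. The first is
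$$E_{x|y}(R_x)=\max_{0\le\rho\le1}[\rho R_x-\Gamma(\rho)].$$
The sphere-packing argument matches it only for $R_x\le\Gamma'(1)$.

**Theorem 3.** *Suppose $P_{XY}$ is not a product law, and some $y_0$ has $P_{XY}(x,y_0)>0$ for all $x$. There is $\eta>0$, depending only on $P_{XY}$, such that the following holds whenever*
$$\Gamma'(1)<R_x\le\Gamma'(1)+(1-\delta)\eta .$$
*Every sequence of rate-$R_x$ codes for $X^n$ has error probability at least $e^{-nE_{x|y}(R_x)-o(n)}$, even if $P_{XY}$ and $d$ are known and the decoder is given $Y^n$.*

*Hence, when $E_{x|y}$ is the smallest of the three terms, Merhav's universal scheme has the best exponent of all codes.*

The same holds with $X$ and $Y$ exchanged. The case $d=0$ is ordinary Slepian–Wolf coding.

## 2. The overlap inequality

All three theorems follow from one inequality.

A code is a list $x^1,\dots,x^M\in\mathcal X^n$, with repetitions allowed. An **$(R,P)$-sequence** is a sequence of codes, with $n\to\infty$ possibly along a subsequence, such that $\frac1n\log M\to R$ and all words of each code have a common type $P_n\to P$.

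A **test pair** $(P,V)$ is an input law and a channel such that $D(V_a\|Q)<\infty$ for every $a$, where $Q=\sum_aP(a)V_a$. Write $I=I(P,V)$ for the mutual information, and put
$$v_a=\frac{dV_a}{dQ},\qquad \mathbf v_j(y)=\prod_{i=1}^nv_{x_i^j}(y_i).$$

For nonnegative numbers, let
$$\Phi(z_1,\dots,z_M)=\sum_jz_j-\max_jz_j .$$
This is the least total weight that remains when a decoder selects one index. It is homogeneous and nondecreasing in each argument. It is at least the sum of its values on any disjoint groups of indices. In particular, $\Phi\ge\min(z_j,z_l)$ for $j\ne l$.

We say that **the overlap inequality holds at rate $R$** if every $(R,P)$-sequence satisfies
$$\mathbb E_{Q^n}\Phi(\mathbf v_1^2,\dots,\mathbf v_M^2)\ge M^2e^{-o(n)}.\tag{1}$$

**Theorem 4.**

1. *Given $q$, $\beta>0$ and $I_0>0$, there is $\eta=\eta(q,\beta,I_0)>0$ such that (1) holds for every test pair with $\beta(V)\ge\beta$ and $I\ge I_0$, at every rate $R\in[I-\eta,I)$.*
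2. *Given $\gamma>0$, there is $\zeta_0>0$ such that (1) holds for every test pair with $|v_a-1|\le\zeta\le\zeta_0$ for all $a$, at every rate $R\in[\gamma\zeta^2,I)$.*

**Outline and credits.** We condition on a slightly degraded copy of the output. This leaves a short list of codewords, to be distinguished through a very weak channel. Such lists go back to the Elias bound and the straight-line bound [3], and an auxiliary receiver is central to [13].

A single confusable pair in the list cannot give the exact exponent, so we sum the contributions of all pairs. This takes three steps:

- We remove the diagonal from a positive semidefinite sum by truncating it to low degree, in the spirit of Sidelnikov and Welch [17].
- We restrict to pairs whose likelihoods nearly tie. For this we prove a weighted form of the symmetrization principle of Berlekamp and Komlós [3, 18], using a Delsarte-type sign argument.
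- We show that the resulting error events have subexponential multiplicity.

The plan of perturbing an Elias-type argument by a small positive semidefinite term was also suggested by the classical–quantum view of code bounds in [19].

## 3. Two lemmas

Products and functions of matrices are taken entrywise. We write $\mathbf 1$ for the all-ones matrix and $\sum K$ for the sum of the entries of $K$. By Schur's theorem, entrywise products of positive semidefinite (PSD) matrices are PSD.

**Lemma 5 (weighted symmetrization).** *Let $x^1,\dots,x^L\in\mathcal X^n$. Let $t_1,\dots,t_n$ be real antisymmetric $q\times q$ matrices of operator norm at most $1$, and put*
$$t(j,l)=\frac1n\sum_it_i(x_i^j,x_i^l).$$
*Let $K$ and $B$ be real PSD $L\times L$ matrices with $K(j,l)\ge0$ and $B(j,l)\le\Lambda$ for all $j,l$. For an integer $m\ge1$, let*
$$\mathcal G=\{(j,l):B(j,l)>-1,\ t(j,l)^2\le3(1+\Lambda)/m\}.$$
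*Then*
$$\sum_{(j,l)\in\mathcal G}K(j,l)\ge\frac{\sum K}{e^m(1+\Lambda)}.$$

*Proof.* Let $D(j,l)$ be the fraction of positions where $x^j$ and $x^l$ agree. For $|\nu|\le m$, each matrix $m\,\mathrm{Id}+\mathrm i\nu t_i$ is Hermitian PSD. Hence so is $mD+\mathrm i\nu t$, and the exponential series gives $e^{mD+\mathrm i\nu t}\succeq\mathbf 1$.

It follows that $e^{mD}\psi(t)\succeq\mathbf 1$ for every trigonometric polynomial $\psi$ of degree at most $m$ with nonnegative Fourier coefficients and $\psi(0)=1$. Two such polynomials are
$$\psi_0(t)=\cos^{2m-2}(t/2),\qquad \psi_1(t)=-\frac2m\frac{d^2}{dt^2}\cos^{2m}(t/2)=\psi_0(t)\,[1-m(1-\cos t)].$$
Therefore
$$\Psi:=e^{mD}\psi_1(t)+e^{mD}\psi_0(t)B=e^{mD}\psi_0(t)\,[1+B-m(1-\cos t)]\succeq\mathbf 1,$$
and so $\sum K\Psi\ge\sum K$.

Every entry of $\Psi$ is at most $e^m(1+\Lambda)$. Since $|t|\le1$, we have $1-\cos t\ge t^2/3$, so $\Psi\le0$ outside $\mathcal G$. The entries of $K$ are nonnegative, and the lemma follows. ∎

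Let $e_j$ denote the $j$-th elementary symmetric polynomial.

**Lemma 6 (truncation).** *Let $g_1,\dots,g_n$ be real with $|g_i|\le\varepsilon\le1/160$. Let $k\ge10^4\varepsilon^2n$ be a positive even integer. Put*
$$S=\sum_ig_i,\qquad G=\prod_i(1+g_i),\qquad K=\sum_{j=0}^ke_j(g).$$
*Then $K>0$. If $S\ge-k/10$, then also $K\le2G$.*

*Proof.* Put $\sigma=\varepsilon^2n$ and $F(z)=\prod_i(1+zg_i)$. The inequality $\log(1+g)\ge g-g^2$ gives
$$G\ge e^{S-\sigma}.\tag{2}$$

*Case $|S|\le k/10$.* For complex $z$ we have $|1+zg|^2\le\exp(2g\operatorname{Re}z+|z|^2g^2)$. Thus $|F(z)|\le e^{2|S|+2\sigma}$ on $|z|=2$. Cauchy's estimate and (2) give
$$|G-K|\le2^{-k}e^{2|S|+2\sigma}\le2^{-k}e^{3|S|+3\sigma}G\le e^{-0.39k}G\le G/2.$$

*Case $|S|>k/10$.* We first claim that if $|\lambda_i|\le2\varepsilon$ and $\sum_i\lambda_i\ge0.09k$, then
$$e_j(\lambda)\ge e_{j-1}(\lambda)/40>0\qquad(1\le j\le k+1).$$
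Newton's identity reads $je_j=\sum_{l=1}^j(-1)^{l-1}e_{j-l}\sum_i\lambda_i^l$. By induction, $0<e_{j-l}\le40^{l-1}e_{j-1}$. Hence
$$\frac{je_j}{e_{j-1}}\ge0.09k-n\sum_{l\ge2}(2\varepsilon)^l40^{l-1}\ge0.09k-320\sigma\ge\frac{k+1}{40},$$
which proves the claim.

For $z\in[0,1]$, put $\lambda_i=g_i/(1+zg_i)$. Then
$$|\lambda_i|\le2\varepsilon,\qquad\Big|\sum_i\lambda_i-S\Big|\le2\sigma,\qquad F^{(j)}(z)=j!\,F(z)\,e_j(\lambda).$$
Apply the claim to $\lambda$ or to $-\lambda$. It shows that $F^{(j)}(z)$ has the sign of $S^j$ for all $j\le k+1$.

By Taylor's theorem, $G-K=F^{(k+1)}(z)/(k+1)!$ for some $z\in[0,1]$. Since $k$ is even, $G-K$ has the sign of $S$. If $S<-k/10$, this gives $K>G>0$. If $S>k/10$, it gives $K<G$, and every term $F^{(j)}(0)/j!$ of $K$ is positive. ∎

## 4. Short lists over a weak channel

**Proposition 7.** *For all $b\ge1$ and $c>0$ there is $\varepsilon_0(b,c)>0$ with the following property. Fix $0<\varepsilon\le\varepsilon_0$ and put $N=\varepsilon n$. Let $(r_{i,a})_{a\in\mathcal X}$, $1\le i\le n$, be independent random vectors with*
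$$0\le r_{i,a}\le b,\qquad\mathbb Er_{i,a}=1,\qquad\operatorname{Var}r_{i,a}\le\varepsilon .$$
*Let $x^1,\dots,x^L\in\mathcal X^n$ satisfy*
$$\sum_i\operatorname{Var}r_{i,x_i^j}\ge cN\ \text{ for all }j,\qquad\tfrac12\sqrt\varepsilon\,N\le\log L\le2\sqrt\varepsilon\,N .$$
*Put $\mathbf r_j=\prod_ir_{i,x_i^j}$. Then, for $n\ge n_0$,*
$$\mathbb E\,\Phi(\mathbf r_1^2,\dots,\mathbf r_L^2)\ge L^2e^{-O(n^{3/4})},$$
*where $n_0$ and the implied constant depend only on $q,b,c,\varepsilon$.*

*Proof.* Put $\tau=c/(32b)$ and $k=2\lceil5000\,\varepsilon N\rceil$. Choose $\varepsilon_0\le1/160$ so that, for every $\varepsilon\le\varepsilon_0$ and all large $n$,
$$10\sqrt\varepsilon\le c,\qquad2\sqrt\varepsilon+10b\varepsilon^{1/4}\le\frac\tau2,\qquad k\le N,\qquad k\log\frac{eN}k\le\frac14\sqrt\varepsilon\,N.\tag{3}$$
This is possible because $k\log(eN/k)=O(\varepsilon\log(1/\varepsilon))N$. Below, $\Phi$ means $\Phi(\mathbf r_1^2,\dots,\mathbf r_L^2)$.

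Let $f_{ij}=r_{i,x_i^j}-1$, and regard $F_j=(f_{1j},\dots,f_{nj})$ as a vector in the direct sum of $n$ copies of real $L^2$. Define
$$g_i(j,l)=\mathbb E[f_{ij}f_{il}],\qquad S(j,l)=\sum_ig_i(j,l)=\langle F_j,F_l\rangle,$$
$$G(j,l)=\mathbb E[\mathbf r_j\mathbf r_l]=\prod_i(1+g_i(j,l)).$$
Each matrix $g_i$ is PSD with entries bounded by $\varepsilon$ in absolute value. Also $cN\le\|F_j\|^2\le N$. By (2), $G\ge e^{S-\varepsilon N}$.

Let $T_{jl}$ be the probability measure with density $\mathbf r_j\mathbf r_l/G(j,l)$. The $n$ coordinates remain independent under $T_{jl}$.

**Step 1: balanced pairs.** Consider $\log(r_{i,a}/r_{i,a'})$ under the law with density proportional to $r_{i,a}r_{i,a'}$. The function $zz'\log^2(z/z')$ is bounded on $(0,b]^2$, and the normalizing constant is at least $1/2$. So the second moment is at most some $C_0^2$ depending only on $b$.

Write the mean as $qC_0\,t_i(a,a')$. Then $t_i$ is antisymmetric with entries at most $1/q$ in absolute value, so its operator norm is at most $1$. Define $t(j,l)$ as in Lemma 5, and set
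$$m=\lceil\sqrt n\rceil,\qquad\Lambda=1/\varepsilon,\qquad J=e^m(1+\Lambda).$$
Call $(j,l)$ *balanced* if $t(j,l)^2\le3(1+\Lambda)/m$.

For a balanced pair, $\log(\mathbf r_j/\mathbf r_l)$ has mean $O(n^{3/4})$ and variance $O(n)$ under $T_{jl}$. By Chebyshev's inequality there is $\ell=O(n^{3/4})$ such that all balanced pairs satisfy
$$T_{jl}\big(|\log(\mathbf r_j/\mathbf r_l)|\le\ell\big)\ge3/4.\tag{4}$$
On this event, if $j\ne l$,
$$\mathbf r_j\mathbf r_l\le e^\ell\min(\mathbf r_j^2,\mathbf r_l^2)\le e^\ell\Phi.\tag{5}$$

Suppose some balanced pair with $j\ne l$ has $S(j,l)\ge5\sqrt\varepsilon N$. Then
$$\mathbb E\Phi\ge\tfrac34e^{-\ell}G(j,l)\ge\tfrac34e^{-\ell}e^{4\sqrt\varepsilon N}\ge\tfrac34e^{-\ell}L^2,$$
and we are done. So assume from now on that
$$S(j,l)<5\sqrt\varepsilon\,N\quad\text{for all balanced pairs with }j\ne l.\tag{6}$$

**Step 2: caps are small.** For a unit vector $\xi$, let
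$$\mathcal C(\xi)=\{j:\langle F_j,\xi\rangle\ge(6\sqrt\varepsilon\,N)^{1/2}\}.$$
We claim that $|\mathcal C(\xi)|\le J$. Apply Lemma 5 to the words in this cap, with $K=\mathbf 1$ and
$$B(j,l)=\frac{S(j,l)-\langle F_j,\xi\rangle\langle F_l,\xi\rangle}{\varepsilon N}.$$
The numerator is the Gram matrix of the projections onto $\xi^\perp$, so $B$ is PSD with entries at most $\Lambda$.

The lemma gives at least $|\mathcal C(\xi)|^2/J$ balanced pairs with $B>-1$. If $|\mathcal C(\xi)|>J$, one of them has $j\ne l$. That pair has $S(j,l)>6\sqrt\varepsilon N-\varepsilon N$, contradicting (6).

**Step 3: the off-diagonal sum is large.** Define
$$K=\sum_{\substack{A\subseteq\{1,\dots,n\}\\|A|\le k}}\ \prod_{i\in A}g_i .$$
Every term is PSD and the empty set contributes $\mathbf 1$, so $\sum K\ge L^2$. By Lemma 6, all entries of $K$ are positive. By (3),
$$K(j,j)\le\sum_{p=0}^k\frac{N^p}{p!}\le\Big(\frac{eN}k\Big)^k\le\sqrt L .$$

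Let $\mathcal G^*$ be the set of balanced pairs with $j\ne l$ and $S(j,l)>-\varepsilon N$. On this set, Lemma 6 gives $K\le2G$. Lemma 5 with $B=S/(\varepsilon N)$ now yields, for large $n$,
$$\sum_{\mathcal G^*}G(j,l)\ge\frac12\Big(\frac{L^2}J-L^{3/2}\Big)\ge\frac{L^2}{4J}.\tag{7}$$

**Step 4: the error events have small multiplicity.** Call an index $h$ *active* if $\mathbf r_h\ge e^{\tau N}$. For $(j,l)\in\mathcal G^*$, let $\mathcal E_{jl}$ be the event that

- $|\log(\mathbf r_j/\mathbf r_l)|\le\ell$,
- both $j$ and $l$ are active, and
- at most $J$ indices are active.

We show that $T_{jl}(\mathcal E_{jl})\ge1/2$ for large $n$.

By (6) and (3), $\|F_j-F_l\|^2\ge2cN-10\sqrt\varepsilon N\ge cN$. For mean-one variables $r,r'\in[0,b]$,
$$\mathbb E\sqrt{rr'}=1-\tfrac12\mathbb E(\sqrt r-\sqrt{r'})^2\le1-\frac{\mathbb E(r-r')^2}{8b}.$$
Multiplying over coordinates gives $\mathbb E\sqrt{\mathbf r_j\mathbf r_l}\le e^{-4\tau N}$. Since $G(j,l)\ge e^{-2\varepsilon N}$,
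$$T_{jl}(\mathbf r_j\mathbf r_l\le e^{4\tau N})\le\frac{e^{2\tau N}\,\mathbb E\sqrt{\mathbf r_j\mathbf r_l}}{G(j,l)}\le e^{-2(\tau-\varepsilon)N}\to0.\tag{8}$$
If $\mathbf r_j\mathbf r_l>e^{4\tau N}$ and the event in (4) occurs, both factors exceed $e^{2\tau N-\ell/2}$. So both indices are active.

To control the other indices, let $\Theta=(\Theta_1,\dots,\Theta_n)$, where
$$\Theta_i=\frac{r_{i,x_i^j}\,r_{i,x_i^l}}{1+g_i(j,l)}-1.$$
Each $\Theta_i$ has mean zero. The identity $rr'-1=r(r'-1)+(r-1)$ shows that the numerator has standard deviation at most $2b\sqrt\varepsilon$. Hence $\|\Theta\|\le4b\sqrt N$.

Write $\Theta=\|\Theta\|\xi$ with $\xi$ a unit vector. For $h\notin\mathcal C(\xi)$,
$$\mathbb E_{T_{jl}}\mathbf r_h=\prod_i\big(1+\mathbb E[f_{ih}\Theta_i]\big)\le e^{\langle F_h,\Theta\rangle}\le e^{10b\varepsilon^{1/4}N}.$$
By Markov's inequality and (3), the $T_{jl}$-probability that some index outside $\mathcal C(\xi)$ is active is at most
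$$Le^{(10b\varepsilon^{1/4}-\tau)N}\le e^{-\tau N/2}.$$
Together with Step 2, (4) and (8), this proves $T_{jl}(\mathcal E_{jl})\ge1/2$.

**Step 5: conclusion.** At any sample point, at most $J^2$ of the events $\mathcal E_{jl}$ occur. By (5),
$$\sum_{\mathcal G^*}\mathbf r_j\mathbf r_l\,1_{\mathcal E_{jl}}\le J^2e^\ell\,\Phi .$$
The left side has expectation at least $\frac12\sum_{\mathcal G^*}G(j,l)$. By (7), $\mathbb E\Phi\ge L^2/(8J^3e^\ell)$. ∎

## 5. Proof of Theorem 4

Fix a test pair $(P,V)$, and let $U$ be the output of a further channel with input $Y$. Write $\mathbb Q$ for the law of $(Y,U)$ when $Y\sim Q$. Define
$$\bar v_a(U)=\mathbb E_{\mathbb Q}[v_a(Y)\mid U],\qquad r_a=\frac{v_a(Y)}{\bar v_a(U)},\qquad\sigma_a^2(U)=\operatorname{Var}_{\mathbb Q}(r_a\mid U),$$
with $r_a=1$ when $\bar v_a(U)=0$. Under input $a$, the law of $U$ has density $\bar v_a$ with respect to its law under $\mathbb Q$. Mutual informations refer to the Markov chain $X\to Y\to U$ with $X\sim P$.

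**Lemma 8.** *Let $0<\varepsilon\le\varepsilon_0(b,c)$. Suppose that $r_a\le b$ and $\sigma_a^2\le\varepsilon$ almost surely for every $a$, and that $I(X;Y|U)\ge2c\varepsilon$. Then (1) holds at the rate $R=I(X;U)+\varepsilon^{3/2}$.*

*Proof.* Put $I_U=I(X;U)$. Since $r\log r\le r^2-r$,
$$\sum_aP(a)\,\mathbb E_{\mathbb Q}[\bar v_a\sigma_a^2]\ge\sum_aP(a)\,\mathbb E_{\mathbb Q}[\bar v_a\,r_a\log r_a]=I(X;Y|U)\ge2c\varepsilon .$$

Take an $(R,P)$-sequence. For $u=(u_1,\dots,u_n)$, let $\mathcal L(u)$ be the set of indices $j$ satisfying
$$\Big|\frac1n\sum_i\log\bar v_{x_i^j}(u_i)-I_U\Big|\le\delta_n,\qquad\sum_i\sigma^2_{x_i^j}(u_i)\ge c\varepsilon n .$$
The variable $\log\bar v_a(U)$ is integrable under input $a$, because $D(V_a\|Q)<\infty$. By the law of large numbers, we can choose $\delta_n\to0$ so that $j\in\mathcal L(U^n)$ with probability at least $1/2$ when $x^j$ is sent. This is uniform in $j$, since all words have the same type. Changing measure gives
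$$\mathbb E_{\mathbb Q^n}|\mathcal L(U^n)|\ge\tfrac12Me^{-n(I_U+\delta_n)}.$$

Set $L=\lfloor\frac14Me^{-n(I_U+\delta_n)}\rfloor$, so that $\frac1n\log L\to\varepsilon^{3/2}$. Split each list into groups of size $L$ and discard the remainder. The expected number of groups is at least $\mathbb E|\mathcal L|/L-1\ge1$.

Given $U^n=u$, the $Y_i$ are independent under $\mathbb Q^n$, and each group satisfies the hypotheses of Proposition 7. Its members also satisfy $\mathbf v_j\ge e^{n(I_U-\delta_n)}\mathbf r_j$. Summing over groups and averaging over $u$ gives
$$\mathbb E_{Q^n}\Phi(\mathbf v_1^2,\dots,\mathbf v_M^2)\ge e^{2n(I_U-\delta_n)}L^2e^{-O(n^{3/4})}=M^2e^{-o(n)}.\qquad∎$$

**Proof of part 1.** Choose $\alpha\in(0,\beta/4]$ with $h_2(\alpha)+\alpha\log q\le I_0/2$, where $h_2$ is binary entropy. Define sets of outputs
$$\mathcal A=\{\max_av_a\le q/\alpha\},\qquad\mathcal B=\mathcal A\cap\{\min_av_a\ge\beta/2\}.$$
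Markov's inequality gives $Q(\mathcal A^c)\le\alpha$. The function $\min_av_a$ is at most $1$ and has mean at least $\beta$. Hence $Q(\mathcal B)\ge\beta/2-\alpha\ge\beta/4$.

For $0\le\theta\le\beta/8$, define $U$ as follows. If $Y\in\mathcal A$, then with probability $\theta$ let $U$ be an independent sample from $Q(\cdot|\mathcal B)$. In all other cases let $U=Y$.

If $U\notin\mathcal B$, then $Y=U$ and $r_a=1$. Given $U=u\in\mathcal B$, the $\mathbb Q$-probability that a replacement occurred is
$$p=\frac{\theta\,Q(\mathcal A)/Q(\mathcal B)}{1-\theta+\theta\,Q(\mathcal A)/Q(\mathcal B)}\le\frac{4\theta}\beta\le\frac12 .$$
In this case $\bar v_a(u)\ge\beta/4$ and $Y\in\mathcal A$. Also $r_a$ takes one fixed value with conditional probability at least $1-p$. Therefore
$$r_a\le b:=\frac{4q}{\alpha\beta},\qquad\sigma_a^2\le pb^2\le\varepsilon:=\frac{4b^2\theta}\beta .$$

Let $U'$ be an erasure symbol when a replacement occurs, and let $U'=Y$ otherwise. Then $U$ is a degraded version of $U'$, so
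$$I(X;Y|U)\ge I(X;Y|U')=\theta\,Q(\mathcal A)\,I(X;Y\mid Y\in\mathcal A).$$
The chain rule gives
$$I\le h_2(\alpha)+\alpha\log q+Q(\mathcal A)\,I(X;Y\mid Y\in\mathcal A).$$
Thus $I(X;Y|U)\ge\theta I_0/2=2c\varepsilon$, where $c=\beta I_0/(16b^2)$.

The constants $b$ and $c$ depend only on $q,\beta,I_0$. Let $\theta_0\le\beta/8$ be the value of $\theta$ for which $\varepsilon=\varepsilon_0(b,c)$. Lemma 8 applies at each rate
$$R(\theta)=I(X;U)+\varepsilon^{3/2},\qquad0<\theta\le\theta_0 .$$
By dominated convergence, $R(\theta)$ is continuous, and $R(0)=I$. By (3),
$$R(\theta_0)\le I-2c\varepsilon_0+\varepsilon_0^{3/2}\le I-c\varepsilon_0 .$$
So we may take $\eta=c\varepsilon_0$.

**Proof of part 2.** We may assume $I>\gamma\zeta^2$ and $0<\zeta\le1/2$. Use the same construction with $\mathcal A$ and $\mathcal B$ equal to the whole output space, and with $0\le\theta\le1$. Then $\bar v_a\ge1/2$, and
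$$r_a\le3,\qquad\sigma_a^2\le\varepsilon:=16\theta\zeta^2,\qquad I(X;Y|U)\ge\theta I\ge2(\gamma/32)\varepsilon .$$
Choose $\zeta_0$ so that $16\zeta_0^2\le\varepsilon_0(3,\gamma/32)$ and $64\zeta_0\le\gamma$. Lemma 8 then applies for every $\theta\in(0,1]$. The rate $R(\theta)$ moves continuously from $I$ to $64\zeta^3\le\gamma\zeta^2$. ∎

## 6. Channel coding

Let $\beta=\beta(W)>0$. Define $E(R,P)$ as the supremum of $\liminf(-\frac1n\log P_e)$ over $(R,P)$-sequences and decoders. Keeping the most frequent type in each code and passing to a subsequence shows that
$$\text{for each }R>0\text{ there is }P\text{ with }E(R)\le E(R,P).\tag{9}$$

### Standard facts

For $\rho>0$, put $s=1/(1+\rho)$ and
$$A(\rho,P)=\min_\omega\Big[-(1+\rho)\sum_aP(a)\log Z_a\Big],\qquad Z_a=\int w_a^s\,\omega^{1-s}d\mu,$$
where $\omega$ ranges over probability densities. Set $A(0,P)=0$. This is $\rho$ times the Augustin information of order $s$. We use the following published facts; see [4] for finite outputs and [5, 6] for general outputs.

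- **(F1)** The minimizing law $Q=\omega\mu$ is unique and equivalent to $\sum_aP(a)W_a$. The channel $V$ with $Q$-densities $v_a=(w_a/\omega)^s/Z_a$ satisfies $\sum_aP(a)V_a=Q$.
- **(F2)** $A(\cdot,P)$ is concave and continuously differentiable on $(0,\infty)$, with derivative $I_\rho(P):=I(P,V)$.
- **(F3)** $\max_PA(\rho,P)=E_0(\rho)$.
- **(F4)** $E(R,P)\le\sup_{\rho\ge0}[A(\rho,P)-\rho R]$ for $R>0$. This is the sphere-packing bound.

We need three consequences of $\beta>0$. Write $\underline w=\min_aw_a$.

First, Hölder's inequality gives $Z_a\le1$, so (F1) implies $\omega\ge\underline w$. Hence $Z_a\ge\beta$ and $v_a\omega\ge\underline w$. Also $\mathbb E_Qv_a^{1+\rho}<\infty$. So $(P,V)$ is a test pair with $\beta(V)\ge\beta$.

Second, $A$ is jointly continuous in $(\rho,P)$ for $\rho>0$. Indeed, the minimum may be restricted to $\omega\ge\underline w$. For such $\omega$, the functions $s\mapsto\log Z_a$ are convex with values in $[\log\beta,0]$. They are therefore uniformly Lipschitz on compact subsets of $(0,1)$.

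Third, the choice $\omega=\underline w/\beta$ gives $0\le A\le\log(1/\beta)$. By concavity,
$$\rho\,I_\rho(P)\le\log(1/\beta).\tag{10}$$

### The new converse

**Lemma 9.** *Let $\rho\ge1$, and let $V$ be as in (F1). If (1) holds for $(P,V)$ at rate $R$, then*
$$E(R,P)\le A(\rho,P)-\rho R .$$

*Proof.* We have $w_a\ge Z_a^{1+\rho}v_a^{1+\rho}\omega$. Thus, for any $(R,P)$-sequence and any decoder $\hat\jmath$,
$$P_e\ge e^{-nA(\rho,P)-o(n)}\,\frac1M\sum_j\mathbb E_{Q^n}\big[\mathbf v_j^{1+\rho}\,1\{\hat\jmath\ne j\}\big].$$
Apply Jensen's inequality under the probability measure $M^{-1}\mathbf v_j(y)\,Q^n(dy)$ on pairs $(j,y)$. It shows that the last average is at least
$$\Big(\frac1M\sum_j\mathbb E_{Q^n}\big[\mathbf v_j^2\,1\{\hat\jmath\ne j\}\big]\Big)^\rho\ge\Big(\frac{\mathbb E_{Q^n}\Phi(\mathbf v_1^2,\dots,\mathbf v_M^2)}M\Big)^\rho\ge M^\rho e^{-o(n)}.\qquad∎$$

Let $\eta=\eta(q,\beta,I_0)$. For every $P$ we obtain
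$$E(R,P)\le\max_{0\le\rho\le1}[A(\rho,P)-\rho R]\le E_r(R)\qquad\text{if }R\ge\max\{I_0,\ I_1(P)-\eta\}.\tag{11}$$
If $R\ge I_1(P)$, this follows from (F4) and (F2). Otherwise it follows from Theorem 4 and Lemma 9 with $\rho=1$.

The middle expression in (11) is the constant-composition random-coding exponent. So that exponent is also exact on an interval below its own critical rate $I_1(P)$, whenever $I_1(P)>0$.

### Proof of Theorem 1

We first check that $R_{cr}>0$. Choose $P$ with $A(1,P)=E_0(1)>0$. If $I_1(P)=0$, then $v_a=1$ for all $a$ in the support of $P$. For these letters $w_a=Z_a^2\omega$, so $Z_a=1$ and $A(1,P)=0$, a contradiction. Hence $I_1(P)>0$ and
$$\lim_{R\downarrow0}E_{sp}(R)=\sup_\rho E_0(\rho)>E_0(1)=E_r(0).$$
This gives $R_{cr}>0$. Both $E_r$ and $E_{sp}$ are finite and convex, hence continuous on $(0,\infty)$, and they agree on $[R_{cr},\infty)$.

**Claim.** *If $R_k\to R>0$ and $E(R_k)>E_r(R_k)$ for all $k$, then $\limsup_kE(R_k)<E_{sp}(R)$.*

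Pass to a subsequence attaining the limit superior, with $R_k\ge R/2$. Put $\eta=\eta(q,\beta,R/2)$, and choose $P_k$ as in (9). By (11), $I_1(P_k)>R_k+\eta$.

By (F2) and (10), there is $\rho_k\in(1,\eta^{-1}\log(1/\beta)]$ with $I_{\rho_k}(P_k)=R_k+\eta$. Theorem 4 and Lemma 9 give
$$E(R_k)\le A(\rho_k,P_k)-\rho_kR_k .$$

Pass to a further subsequence with $(\rho_k,P_k)\to(\rho,P)$. The tangent inequalities
$$A(\rho',P_k)\le A(\rho_k,P_k)+(\rho'-\rho_k)(R_k+\eta)\qquad(\rho'>0)$$
pass to the limit, so $I_\rho(P)=R+\eta$. The function $\rho'\mapsto A(\rho',P)-\rho'R$ therefore has positive derivative at $\rho$, and is not maximized there. Consequently
$$\lim_kE(R_k)\le A(\rho,P)-\rho R<E_{sp}(R),$$
which proves the claim.

If no $R_*$ existed, there would be rates $R_k\uparrow R_{cr}$ with $E(R_k)>E_r(R_k)$. Since $E_r(R_k)\to E_{sp}(R_{cr})$, this contradicts the claim.

Finally, let $0<R<R_{cr}$. If $E(R)=E_r(R)$, then $E(R)<E_{sp}(R)$ by the definition of $R_{cr}$. Otherwise apply the claim to the constant sequence $R_k=R$. ∎

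### Proof of Theorem 2

Take $\zeta_0$ from Theorem 4. Let $R\ge\gamma\zeta^2$, and choose $P$ as in (9). If $R\ge I_1(P)$, then (F2)–(F4) give $E(R)\le E_r(R)$.

Otherwise, let $V$ be the channel of (F1) with $\rho=1$. Then
$$\frac{v_a}{v_{a'}}=\sqrt{\frac{w_a}{w_{a'}}}\cdot\frac{Z_{a'}}{Z_a}\le1+\zeta .$$
Since $\sum_aP(a)v_a=1$, we get $|v_a-1|\le\zeta$. Part 2 of Theorem 4 and Lemma 9 give $E(R)\le A(1,P)-R\le E_r(R)$. ∎

## 7. Slepian–Wolf coding: proof of Theorem 3

Define the probability laws
$$P^*(x,y)=\frac1{\kappa_1}\sqrt{P_{XY}(x,y)}\sum_{x'}\sqrt{P_{XY}(x',y)},\qquad P_2(x)=\sqrt{P_X(x)/\kappa_2},$$
where $\kappa_1$ and $\kappa_2$ are normalizing constants. Then
$$\Gamma(1)=(1-\delta)\log\kappa_1+\delta\log\kappa_2 .$$
Write $P^*(x,y)=P_1(x)V_x(y)$, and let $Q$ be its $y$-marginal. With $v_x=V_x/Q$, direct substitution gives
$$P_{XY}(x,y)=\kappa_1P_1(x)^2v_x(y)^2Q(y),\qquad P_X(x)=\kappa_2P_2(x)^2.\tag{12}$$

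The laws $P_1$ and $P_2$ are positive. The symbol $y_0$ gives $\beta(V)>0$. By (12), $I=I(P_1,V)>0$, since otherwise $P_{XY}$ would be a product. Set $\eta=\eta(q,\beta(V),I)$.

Put $\bar H=(1-\delta)H(P_1)+\delta H(P_2)$, where $H$ is entropy. Differentiating $\Gamma$ gives
$$\Gamma'(1)=(1-\delta)H_{P^*}(X|Y)+\delta H(P_2)=\bar H-(1-\delta)I .$$
The hypothesis on $R_x$ therefore says exactly that
$$R:=\frac{\bar H-R_x}{1-\delta}\in[I-\eta,I).$$

Choose types of lengths $n-d$ and $d$ nearest to $P_1$ and $P_2$, respectively. Let $\mathcal T$ be the set of words whose first $n-d$ letters and last $d$ letters have these types. Then $|\mathcal T|=e^{n\bar H+o(n)}$.

Consider any encoder with $M_x=e^{nR_x+o(n)}$ bins, and put $M=\lfloor|\mathcal T|/(2M_x)\rfloor$. Within each bin, split the words of $\mathcal T$ into groups of size $M$. At most half of $\mathcal T$ is left over, so there are at least $M_x$ groups.

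The first $n-d$ letters of the words in a group form a constant-composition code, possibly with repetitions. Its rate tends to $R$ and its type tends to $P_1$. Apply Theorem 4 to the group that minimizes the left side of (1) at each blocklength. It follows that all groups satisfy (1) with a common $o(n)$ term.

By (12), if $x^j$ belongs to a group, then
$$\Pr\{X^n=x^j,\ Y_{d+1}^n=y\}=e^{n\Gamma(1)-2n\bar H+o(n)}\,\mathbf v_j(y)^2\,Q^{n-d}(y),$$
uniformly in $j$ and $y$. The remaining side information $Y_1^d$ is independent of $(X^n,Y_{d+1}^n)$. For each value of $Y^n$, the decoder is correct on at most one word of each group. Summing over groups gives
$$P_e\ge e^{n\Gamma(1)-2n\bar H-o(n)}\,M_xM^2=e^{-n(R_x-\Gamma(1))-o(n)}.$$
Since $\Gamma$ is convex and $R_x>\Gamma'(1)$, we have $R_x-\Gamma(1)=E_{x|y}(R_x)$.

A decoder given $Y^n$ can simulate any second encoder, so the bound applies to every two-encoder code. When $E_{x|y}$ is the smallest of the three terms, Theorem 1 of [1] attains it without knowledge of $P_{XY}$ or $d$. ∎

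## 8. What remains open

We have not determined the least possible $R_*$, or the reliability function below it. The proof needs bounded conditional likelihood ratios, so it does not cover every channel whose zero-error capacity is zero. For two encoders, the sum-rate term $E_{xy}$ beyond its own critical rate is not treated.
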